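\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\ex}{ex}
\newcommand{\smallheading}[1]{\par\medskip\noindent\textit{#1}\par\smallskip}

\begin{document}

\title{Partial Latin Squares of Prescribed Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the existence problem for partial Latin squares with a prescribed
number of entries in each row, in each column, and of each symbol.  Let $N$ be
the total number of entries, and let $R(x)$, $C(y)$, and $S(z)$ be the sums of
the $x$ largest row counts, the $y$ largest column counts, and the $z$ largest
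symbol counts.  The square exists if and only if
$R(x)+C(y)+S(z)\le N+xy+yz+zx$ for all nonnegative integers $x,y,z$.  This is
an exact three-dimensional Gale--Ryser theorem.  It characterizes the degree
sequences of linear tripartite $3$-uniform hypergraphs, and the proof
constructs a realization in polynomial time.  More generally, we determine when
an edge-colored bipartite multigraph exists with given degrees, given color
class sizes, a bound on the multiplicities, and a degree bound for each color.
Ryser's maximum term rank formula and the Latin tableau conjecture are special
cases.
\end{abstract}

\maketitle

\section{Introduction}
A \emph{partial Latin square} is a finite array in which each cell is empty or
holds one symbol, and no symbol is repeated in a row or in a column.  Empty rows
and columns play no part in this paper, so we do not specify an order.  Suppose
that there are $N$ entries, that row $i$ has $r_i$ of them, that column $j$ has
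$c_j$, and that symbol $k$ is used $s_k$ times.  After relabeling, the sequences
\[
 r=(r_1,\dots,r_p),\qquad c=(c_1,\dots,c_q),\qquad s=(s_1,\dots,s_w)
\]
are positive and nonincreasing, so they are partitions of $N$.  The triple
$(r,c,s)$ is the \emph{type} of the square.  We extend each partition by zeros
and write $R(x)$, $C(y)$, and $S(z)$ for the sums of the first $x$, $y$, and $z$
terms of $r$, $c$, and $s$, respectively.

Which triples are types?  The notion goes back to work of Keedwell on critical
sets \cite{Keedwell}.  Aryapoor \cite{Aryapoor} posed the existence question
and answered weaker forms of it, such as the one in which $r$, $c$, and only
the number of symbols are prescribed.  Falc\'on \cite{Falcon} used computer
algebra to classify by type the arrays with at most six rows, columns, and
symbols.

The question has two other useful forms.  If each entry is regarded as a triple
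consisting of a row, a column, and a symbol, then types are the degree sequences
of tripartite $3$-uniform hypergraphs that are \emph{linear}, meaning that two
edges share at most one vertex.  Without linearity, recognizing degree sequences
is NP-complete, both for tripartite \cite{BDG} and for general \cite{DLMO}
$3$-uniform hypergraphs.  If instead each entry is regarded as a colored edge
between its row and its column, then we are asking for a simple bipartite graph
with degrees $r$ and $c$ that decomposes into matchings of sizes
$s_1,\dots,s_w$.  For a fixed bipartite graph, such decompositions were studied
by Folkman and Fulkerson \cite{FF}, who settled the case of two distinct sizes.

In two dimensions the answer is the theorem of Gale \cite{Gale} and Ryser
\cite{Ryser57}: a $(0,1)$-matrix with row sums $r$ and column sums $c$ exists if
and only if $R(x)+C(y)\le N+xy$ for all $x,y\ge0$.  Any two of the three
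partitions in a type must satisfy this condition, but that is not enough.  For
example, $r=c=s=(3,1,1)$ passes all three tests and is not a type.  Our first
theorem supplies the missing conditions.

\begin{theorem}\label{thm:type}
Let $r,c,s$ be partitions of $N$.  There is a partial Latin square of type
$(r,c,s)$ if and only if
\begin{equation}\label{eq:type}
 R(x)+C(y)+S(z)\le N+xy+yz+zx
\end{equation}
for all integers $x,y,z\ge0$.
\end{theorem}

The Gale--Ryser conditions are the cases in which one of $x,y,z$ is zero, and
the example above fails at $x=y=z=1$.  We obtain Theorem~\ref{thm:type} from a
more general statement, in which a cell may hold several entries and a symbol
may be repeated in a line.

\begin{theorem}\label{thm:general}
Let $r,c,s$ be partitions of $N$, where $s$ has $w$ parts, and let
$\lambda,\mu_1,\dots,\mu_w$ be positive integers.  There is an edge-colored
bipartite multigraph with degree sequences $r$ and $c$ and multiplicities at
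most $\lambda$, in which color $k$ has $s_k$ edges and maximum degree at most
$\mu_k$ for $1\le k\le w$, if and only if
\begin{equation}\label{eq:general}
 R(x)+C(y)\le\lambda xy+\sum_{k=1}^w\min\{s_k,\mu_k(x+y)\}
\end{equation}
for all integers $x,y\ge0$.
\end{theorem}

The closest earlier work concerns the case in which $c$ is the conjugate of $r$.
The filled cells must then form a Young diagram, and the square is called a
\emph{Latin tableau}.  In connection with Rota's basis conjecture, Chow, Fan,
Goemans, and Vondr\'ak \cite{CFGV} proposed a description of the possible symbol
counts, now known as the Latin tableau conjecture.  It implies their wide
partition conjecture for free matroids.  Chow and Tiefenbruck \cite{CT} verified
the former for diagrams inside a $12\times12$ square and proved it for the first
four symbols in every diagram.  Allsop, Kotlar, and Wanless \cite{AKW} proved
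the latter for diagrams with three distinct row lengths, and further families
are treated in \cite{Daugherty}.  Theorem~\ref{thm:type} imposes no relation
between $r$ and $c$, so the set of filled cells has to be found along with the
symbols.  Both conjectures follow from it as special cases.

We expect a similar theorem for graphs that need not be bipartite.  Let $d$ be a
partition of $2N$ with partial sums $D(x)$.  We conjecture that some simple
graph with degree sequence $d$ decomposes into matchings of sizes
$s_1,\dots,s_w$ if and only if
$D(x)+D(y)\le x(y-1)+\sum_k\min\{2s_k,x+y\}$ whenever $0\le x\le y$.  Our proof
uses the bipartition and does not give this statement.

The proof works with amalgamated vertices, in the spirit of Hilton's outline
squares \cite{Hilton}.  One extra row and one extra column collect all the
symbols that are missing from the other lines.  We correct the multiplicities
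one antidiagonal at a time, allowing entries to spill onto the next antidiagonal
but no farther.  This restriction determines the number of entries in every
initial rectangle with a corner on the current antidiagonal, and
\eqref{eq:general} then provides a vacancy whenever the corner is overfull.  To
carry the vacancy to the corner, we merge two consecutive lines and split them
again in a different way.  Redistributing edges between two vertices along a
path is a standard device; see, for example, \cite{AMZ,Bryant}.  The additional
step here is to treat two rows and two columns together, so that a path which
would cross the boundary turns from one pair into the other.

Both theorems are proved in Section~\ref{s:main}.  In Section~\ref{s:matrices}
we give a polynomial-time construction, show that fractional and integral
solvability coincide, and extend Ryser's formula for the maximum term rank.

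\section{Preliminaries}\label{s:prelim}
Graphs are finite and bipartite, and they may have parallel edges.  The number
of edges joining $u$ and $v$ in $H$ is the \emph{multiplicity} $m_H(uv)$, and we
omit the subscript when $H$ is understood.  An edge-coloring assigns a color to
each edge.  It is \emph{proper} if every color class is a matching.

We name the vertices in the two parts $a_i$ and $b_j$, and we abbreviate
$m(a_ib_j)$ to $m(i,j)$.  A graph has \emph{degree sequences $r$ and $c$} if
$\deg(a_i)=r_i$ and $\deg(b_j)=c_j$ for all $i$ and $j$.  Writing symbol $k$ in
cell $(i,j)$ for each edge $a_ib_j$ of color $k$ identifies the partial Latin
squares of type $(r,c,s)$ with the properly edge-colored simple graphs that have
degree sequences $r$ and $c$ and have $s_k$ edges of color $k$.

The \emph{conjugate} of a partition $r$ is the partition $r^*$ given by
$r^*_j=|\{i:r_i\ge j\}|$.  Its first $y$ terms sum to $\sum_i\min\{r_i,y\}$.
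One partition of $N$ \emph{dominates} another if each of its partial sums is at
least the corresponding partial sum of the other.

\begin{lemma}\label{lem:equiv}
Condition \eqref{eq:type} is equivalent to condition \eqref{eq:general} with
$\lambda=\mu_1=\dots=\mu_w=1$.
\end{lemma}
\begin{proof}
For all integers $\ell,z\ge0$ we have
$\sum_k\min\{s_k,\ell\}\le z\ell+N-S(z)$, with equality when $z$ is the number
of parts of $s$ that exceed $\ell$.  Taking $\ell=x+y$, we see that
\eqref{eq:general} holds for a pair $(x,y)$ exactly when \eqref{eq:type} holds
for that pair and every $z$.
\end{proof}

Thus Theorem~\ref{thm:type} is a special case of Theorem~\ref{thm:general}.

\section{The existence theorem}\label{s:main}

\smallheading{Switching at four vertices}

\begin{lemma}[Switching]\label{lem:switch}
Let $H$ be an edge-colored graph with parts $A$ and $B$.  Let $a,a'\in A$ and
$b,b'\in B$ be distinct vertices, each incident with exactly one edge of every
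color, and suppose that $m(a'b')=0$.  Let $v\in B\setminus\{b,b'\}$ satisfy
$m(a'v)>m(av)$.  Then, by interchanging $a$ with $a'$ in some color classes and
$b$ with $b'$ in some color classes, we can change the multiplicities as
follows.  One edge moves from $a'v$ to $av$, and in addition one of the
following occurs:
\begin{enumerate}
\item[(i)] one edge moves from $at$ to $a't$, where $t\in B\setminus\{b,b'\}$
and $m_H(at)>m_H(a't)$;
\item[(ii)] one edge moves from $bt$ to $b't$, where $t\in A\setminus\{a,a'\}$
and $m_H(bt)>m_H(b't)$;
\item[(iii)] the multiplicity of $ab$ decreases by one.
\end{enumerate}
No other multiplicity changes, except possibly those of $ab'$ and $a'b$.
\end{lemma}
\begin{proof}
We let $T=\{a,a',b,b'\}$, and we let $\sigma$ and $\tau$ be the transpositions
$(a\,a')$ and $(b\,b')$.  Since $m(a'b')=0$, the set of edges of any one color
inside $T$ is $\varnothing$, $\{ab'\}$, $\{a'b\}$, $\{ab\}$, or $\{ab',a'b\}$.
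We define a digraph $\Gamma$, with loops and parallel arcs allowed, on the
vertices outside $T$ together with a new vertex $*$.  A color with two edges
inside $T$ contributes no arc.  Every other color contributes one arc for each
line of the following table that applies to it, where $f$ and $g$ denote
vertices outside $T$.
\[
\begin{array}{c|c|c|c}
\text{edges inside }T&\text{edges leaving }T\text{ used}&\text{arc}&
\text{permutation}\\ \hline
\text{none}&a'f,\ ag&f\to g&\sigma\\
\text{none}&b'f,\ bg&f\to g&\tau\\
ab'&a'f,\ bg&f\to g&\sigma\tau\\
a'b&b'f,\ ag&f\to g&\sigma\tau\\
ab&a'f&f\to *&\sigma\\
ab&b'f&f\to *&\tau
\end{array}
\]
Each edge leaving $T$ from $a'$ or $b'$ supplies the tail of exactly one arc,
and each edge leaving $T$ from $a$ or $b$ supplies the head of exactly one arc.
Hence a vertex $t\in B\setminus T$ has outdegree $m(a't)$ and indegree $m(at)$,
while a vertex $t\in A\setminus T$ has outdegree $m(b't)$ and indegree $m(bt)$.
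No arc leaves $*$.

No arc leaves the set of vertices reachable from $v$, so the total indegree of
this set is at least its total outdegree.  The outdegree of $v$ exceeds its
indegree.  There is therefore a directed path $P$, without repeated vertices,
from $v$ to a vertex $t$ whose indegree exceeds its outdegree.

To \emph{switch} an arc is to apply the listed permutation to its color class.
At the tail $f$, this moves an edge from $a'f$ to $af$ or from $b'f$ to $bf$,
according to the part containing $f$.  At a head $g\ne*$, it moves an edge from
$ag$ to $a'g$ or from $bg$ to $b'g$.  Inside $T$, it has no effect in the first
two lines, exchanges $ab'$ and $a'b$ in the next two, and replaces $ab$ by $a'b$
or $ab'$ in the last two.

We switch every arc of $P$.  At most one of these arcs enters $*$.  Thus, if two
of them belong to the same color, then that color has no edge inside $T$, and
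the two switches act on disjoint sets of edges.  The effects of the switches
therefore add, and they cancel at each internal vertex of $P$.  At $v$, one edge
moves from $a'v$ to $av$.  At the other end we obtain (i), (ii), or (iii),
according as $t\in B$, $t\in A$, or $t=*$.
\end{proof}

\smallheading{Frames}

Until the end of Proposition~\ref{prop:frames}, we fix $r,c,s$, and $\lambda$,
and we assume that
\begin{equation}\label{eq:proper}
 R(x)+C(y)\le\lambda xy+\sum_{k=1}^w\min\{s_k,x+y\}
 \qquad\text{for all }x,y\ge0.
\end{equation}
A \emph{cell} is now a pair $(i,j)\ne(0,0)$ of nonnegative integers, and its
\emph{level} is $i+j$.  For $i,j\ge1$ we define the \emph{capacities}
\[
 \capa(i,j)=\lambda,\qquad \capa(i,0)=w-r_i,\qquad \capa(0,j)=w-c_j.
\]
Column $0$ will hold the colors missing from each row, and row $0$ will hold the
colors missing from each column.  Since $r$ and $c$ are nonincreasing,
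\begin{equation}\label{eq:mono}
 \capa(i,j)\le\capa(i+1,j)\quad\text{if }i\ge1,\qquad
 \capa(i,j)\le\capa(i,j+1)\quad\text{if }j\ge1.
\end{equation}

For $\ell\ge1$, we let $K_\ell=\{k\in\{1,\dots,w\}:s_k<\ell\}$.  An
\emph{$\ell$-frame} is a graph $H$ with parts $\{a_0,\dots,a_\ell\}$ and
$\{b_0,\dots,b_\ell\}$, edge-colored with the colors in $K_\ell$, such that
\begin{enumerate}
\item[(F1)] there is no edge $a_0b_0$, and each color $k\in K_\ell$ occurs
$\ell-s_k$ times at each of $a_0$ and $b_0$ and exactly once at every other
vertex;
\item[(F2)] $m(i,j)=0$ whenever $i+j>\ell+1$;
\item[(F3)] $m(e)\le\capa(e)$ for every cell $e$ of level less than $\ell$.
\end{enumerate}
A cell $e$ of level at most $\ell$ is \emph{overfull} if $m(e)>\capa(e)$, and it
is \emph{vacant} if $m(e)<\capa(e)$.  By (F3), every overfull cell has level
$\ell$.  The \emph{excess} of $H$ is
\[
 \ex(H)=\sum_{x+y=\ell}\max\{0,\,m(x,y)-\capa(x,y)\}.
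\]
Cells of level $\ell+1$ are unrestricted and do not contribute to the excess.
The \emph{box} of $(x,y)$ is the set of cells $(i,j)$ with $i\le x$ and
$j\le y$.

\begin{lemma}[Finding a vacancy]\label{lem:find}
In an $\ell$-frame, the box of every overfull cell contains a vacant cell.
\end{lemma}
\begin{proof}
Let $(x,y)$ be overfull, so that $x+y=\ell$, and let
\[
 U=\{a_{x+1},\dots,a_\ell\}\cup\{b_{y+1},\dots,b_\ell\}.
\]
Then $|U|=\ell$, and by (F2) no edge has both ends in $U$.  By (F1), a color
$k\in K_\ell$ has $2\ell-s_k$ edges, of which exactly $\ell$ meet $U$.  The
other $\ell-s_k$ are its edges in the box.  The multiplicities in the box
therefore sum to
\[
 \sum_{k\in K_\ell}(\ell-s_k)=w\ell-\sum_{k=1}^w\min\{s_k,\ell\}.
\]
The capacities in the box sum to
\[
 \lambda xy+\sum_{i=1}^x(w-r_i)+\sum_{j=1}^y(w-c_j)
 =w\ell+\lambda xy-R(x)-C(y).
\]
By \eqref{eq:proper}, the first total is at most the second.  Since the box
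contains an overfull cell, it also contains a vacant one.
\end{proof}

\smallheading{Removing the excess}

\begin{lemma}[Moving a vacancy]\label{lem:move}
Let $H$ be an $\ell$-frame, let $(x,y)$ be an overfull cell, and let $(i,j)$ be
a vacant cell in its box.  There is an $\ell$-frame $H'$ such that either
\begin{enumerate}
\item[(a)] $\ex(H')<\ex(H)$; or
\item[(b)] $\ex(H')=\ex(H)$, the cell $(x,y)$ is overfull in $H'$, and its box
contains a cell of level $i+j+1$ that is vacant in $H'$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $(i,j)\ne(x,y)$, so $i+j<\ell$.  By the symmetry between rows and
columns, we may assume that $i<x$.  If $(i+1,j)$ is vacant, then $H'=H$
satisfies (b).  We therefore assume that $m_H(i+1,j)\ge\capa(i+1,j)$.

It is enough to construct a graph $H'$ satisfying (F1) and (F2) such that
\begin{equation}\label{eq:drop}
 m_{H'}(i+1,j)=m_H(i+1,j)-1
\end{equation}
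and
\begin{equation}\label{eq:safe}
 m_{H'}(e)\le\max\{m_H(e),\capa(e)\}
 \qquad\text{for every cell $e$ of level at most }\ell.
\end{equation}
Indeed, \eqref{eq:safe} gives (F3) and shows that no term of the excess
increases.  If (a) fails, then every term is unchanged.  In that case $(x,y)$
remains overfull, and \eqref{eq:drop} shows that $(i+1,j)$ was not overfull in
$H$.  Hence $(i+1,j)$ is vacant in $H'$, and (b) holds.

Suppose first that $i=0$.  Then $1\le j<\ell$ and $m_H(1,j)\ge\lambda\ge1$.  We
choose an edge $a_1b_j$ and let $k$ be its color.  By (F2), the edge of color
$k$ at $b_\ell$ ends at $a_0$ or at $a_1$.  It ends at $a_0$, because $k$ occurs
only once at $a_1$.  We replace the edges $a_1b_j$ and $a_0b_\ell$ of color $k$
by edges $a_0b_j$ and $a_1b_\ell$ of that color.  This preserves (F1) and (F2)
and gives \eqref{eq:drop}.  The only cell of level at most $\ell$ that gains an
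edge is the vacant cell $(0,j)$, so \eqref{eq:safe} holds.

Suppose now that $i\ge1$, and let $h=\ell-i$.  Then $j<h$ and $1\le i,h<\ell$.
By (F2) we have $m_H(i+1,h+1)=0$, and by \eqref{eq:mono},
\begin{equation}\label{eq:source}
 m_H(i+1,j)\ge\capa(i+1,j)\ge\capa(i,j)>m_H(i,j).
\end{equation}
We may thus apply Lemma~\ref{lem:switch} with
\[
 (a,a',b,b')=(a_i,a_{i+1},b_h,b_{h+1}),\qquad v=b_j.
\]
The resulting graph $H'$ satisfies (F1), since the interchanges fix $a_0$ and
$b_0$.  The pairs $ab'$ and $a'b$ are cells of level $\ell+1$, so changes there
affect neither (F2) nor \eqref{eq:safe}.  One edge moves from $(i+1,j)$ to the
vacant cell $(i,j)$.  In outcome (iii), the only other change is that $(i,h)$
loses an edge, and we are done.

In outcomes (i) and (ii), one further edge moves from a cell $e$ to a cell $e'$
with $m_H(e)>m_H(e')$.  These cells are, respectively,
\[
\begin{aligned}
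 e&=(i,g),& e'&=(i+1,g),&&\text{with }g\notin\{h,h+1\},\\
 e&=(g,h),& e'&=(g,h+1),&&\text{with }g\notin\{i,i+1\}.
\end{aligned}
\]
Neither $e$ nor $e'$ is $(i,j)$ or $(i+1,j)$.  In the first case this follows
from \eqref{eq:source}, and in the second it follows from $j<h$.  Hence
\eqref{eq:drop} holds.  Since $m_H(e)>0$, the level of $e$ is at most $\ell+1$,
and the restriction on $g$ excludes levels $\ell$ and $\ell+1$.  Thus $e$ has
level less than $\ell$, and $e'$ has level at most $\ell$, which gives (F2).
Finally, (F3) and \eqref{eq:mono} give
\[
 m_{H'}(e')=m_H(e')+1\le m_H(e)\le\capa(e)\le\capa(e').
\]
This proves \eqref{eq:safe}.
\end{proof}

\begin{proposition}\label{prop:frames}
For every $\ell\ge1$, there is an $\ell$-frame with excess zero.
\end{proposition}
\begin{proof}
Suppose that an $\ell$-frame has positive excess.  We choose an overfull cell,
find a vacant cell in its box by Lemma~\ref{lem:find}, and apply
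Lemma~\ref{lem:move} repeatedly.  Each occurrence of outcome (b) raises the
level of the vacant cell, so outcome (a) occurs within $\ell$ applications.
Repeating this procedure turns any $\ell$-frame into one with excess zero.

It remains to produce an $\ell$-frame, which we do by induction.  Since
$K_1=\varnothing$, the edgeless graph is a $1$-frame.  For $\ell\ge2$, we take
an $(\ell-1)$-frame with excess zero and add the vertices $a_\ell$ and $b_\ell$.
For every $k\in K_\ell$, we add edges $a_\ell b_0$ and $a_0b_\ell$ of color $k$.
For every $k$ with $s_k=\ell-1$, we also add the edges
\[
 a_1b_{\ell-1},\ a_2b_{\ell-2},\ \dots,\ a_{\ell-1}b_1
\]
in color $k$.  Each color in $K_{\ell-1}$ gains one edge at each of
$a_0,b_0,a_\ell,b_\ell$, and each new color occurs once at every vertex.  Hence
(F1) holds.  All the added edges have level $\ell$, so (F2) holds, and (F3)
holds because the previous frame had excess zero.
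\end{proof}

\smallheading{From frames to colorings}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
\emph{Necessity.}  Adding isolated vertices if necessary, we let
$W=\{a_1,\dots,a_x,b_1,\dots,b_y\}$.  The degree sum $R(x)+C(y)$ is the number
of edges with both ends in $W$ plus the number with at least one end in $W$.
The first number is at most $\lambda xy$.  Color $k$ contributes at most
$\min\{s_k,\mu_k(x+y)\}$ to the second.

\emph{Sufficiency.}  Assume first that every $\mu_k$ equals $1$, so that
\eqref{eq:proper} holds.  Recall that $r$ has $p$ parts and $c$ has $q$ parts,
and let $n=p+q$.  Taking $(x,y)=(p,0)$ gives $N\le\sum_k\min\{s_k,p\}$.  Hence
$s_k\le p<n$ for every $k$, and $K_n$ contains all $w$ colors.

By Proposition~\ref{prop:frames}, there is an $n$-frame $H$ in which no cell of
level at most $n$ is overfull.  We let $G$ be obtained by deleting $a_0$ and
$b_0$.  By (F1), color $k$ forms a matching of size $n-(n-s_k)=s_k$ in $G$, so
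$G$ has $N$ edges.  For $1\le i\le n$,
\[
 \deg_G(a_i)=w-m_H(i,0)\ge w-\capa(i,0)=r_i.
\]
The left and right sides both sum to $N$, so $\deg_G(a_i)=r_i$ for every $i$.
In the same way, $\deg_G(b_j)=c_j$ for every $j$.  In particular, every edge
$a_ib_j$ of $G$ has $i\le p$ and $j\le q$.  Its cell has level at most $n$, so
its multiplicity is at most $\lambda$.  After its isolated vertices are removed,
$G$ is the required graph.

For general $\mu_k$, we write $s_k$ as a sum of $\mu_k$ nonnegative integers
$s_{k,1},\dots,s_{k,\mu_k}$ that differ by at most one.  For any integer
$\ell\ge0$, these numbers are all at most $\ell$ or all at least $\ell$.
Therefore
\[
 \sum_{t=1}^{\mu_k}\min\{s_{k,t},\ell\}=\min\{s_k,\mu_k\ell\}.
\]
By \eqref{eq:general}, the partition formed by all the positive $s_{k,t}$
satisfies \eqref{eq:proper}.  The case already proved gives a graph with degree
sequences $r$ and $c$ and multiplicities at most $\lambda$ that decomposes into
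matchings of sizes $s_{k,t}$.  We give color $k$ to the matchings with first
index $k$.  This color has $s_k$ edges and maximum degree at most $\mu_k$.
\end{proof}

By Lemma~\ref{lem:equiv}, this also proves Theorem~\ref{thm:type}.

\section{Hypergraphs, matrices, and tableaux}\label{s:matrices}

\smallheading{Linear tripartite hypergraphs}

\begin{corollary}\label{cor:algorithm}
There is a polynomial-time algorithm that decides whether three given partitions
of $N$ are the degree sequences of the parts of a linear tripartite $3$-uniform
hypergraph, and constructs such a hypergraph when they are.
\end{corollary}
\begin{proof}
The left side of \eqref{eq:type} does not increase when $x$, $y$, or $z$ grows
beyond $p$, $q$, or $w$, respectively.  It therefore suffices to test
$(p+1)(q+1)(w+1)$ inequalities.  If they hold, we follow the proof of
Proposition~\ref{prop:frames} with $\lambda=1$ for $\ell=1,\dots,p+q$.  An
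$\ell$-frame has at most $2w\ell$ edges.  The capacities are nonnegative, by
\eqref{eq:proper} with $x+y=1$, so the excess is also at most $2w\ell$.  Thus
Lemma~\ref{lem:move} is applied $O(w(p+q)^3)$ times in all.  Each application
requires at most one path search in a digraph with at most $2w$ arcs.
\end{proof}

The natural linear relaxation of the problem turns out to be exact.

\begin{corollary}\label{cor:fractional}
Let $r,c,s$ be partitions of $N$.  Suppose that there is a nonnegative real
$p\times q\times w$ array $(\xi_{ijk})$ whose sums over any one index are at
most $1$, and such that
\[
 \sum_{j,k}\xi_{ijk}=r_i,\qquad \sum_{i,k}\xi_{ijk}=c_j,\qquad
 \sum_{i,j}\xi_{ijk}=s_k.
\]
Then there is such an array with all entries in $\{0,1\}$.
\end{corollary}
\begin{proof}
We fix $x,y,z\ge0$.  If a triple $(i,j,k)$ satisfies exactly $t$ of the
conditions $i\le x$, $j\le y$, and $k\le z$, then $t\le1+\binom t2$.
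Multiplying by $\xi_{ijk}$, summing over all triples, and using the bound on the
sums over one index gives \eqref{eq:type}.  The entries of the partial Latin
square provided by Theorem~\ref{thm:type} form the required array.
\end{proof}

\smallheading{Matrices with given line sums}

Let $\mathcal A(r,c)$ be the class of $(0,1)$-matrices with row sums $r$ and
column sums $c$, and suppose that it is nonempty.  A \emph{matching} in a matrix
is a set of ones, no two in the same line.  For $z\ge0$, we let
\[
 \alpha_z=\min_{x,y\ge0}\bigl\{N+xy-R(x)-C(y)+z(x+y)\bigr\},
\]
and for $z\ge1$ we let $\delta_z=\alpha_z-\alpha_{z-1}$.  Ryser's maximum term
rank formula \cite{Ryser58} (see also \cite{Brualdi}) says that $\alpha_1$ is
the largest size of a matching in a member of $\mathcal A(r,c)$.  The other
numbers $\alpha_z$ have a similar meaning, and one decomposition of one matrix
attains all of them.

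\begin{theorem}\label{thm:rank}
The positive terms of $\delta=(\delta_1,\delta_2,\dots)$ form a partition of
$N$, and the following statements hold.
\begin{enumerate}
\item[(i)] A partial Latin square of type $(r,c,s)$ exists if and only if
$\delta$ dominates $s$.
\item[(ii)] In every member of $\mathcal A(r,c)$, a union of $z$ matchings
contains at most $\alpha_z$ ones.
\item[(iii)] Some member of $\mathcal A(r,c)$ decomposes into matchings
$M_1,M_2,\dots$ such that $|M_1\cup\dots\cup M_z|=\alpha_z$ for every $z$.
\end{enumerate}
\end{theorem}
\begin{proof}
In any member of $\mathcal A(r,c)$, inclusion--exclusion shows that at most
$N+xy-R(x)-C(y)$ ones lie outside the first $x$ rows and the first $y$ columns.
A matching has at most $x+y$ ones in those lines, which proves (ii).

The same count gives $\alpha_0\ge0$, and taking $(x,y)=(p,0)$ gives
$\alpha_0=0$.  The term with $x=y=0$ equals $N$, and every other term is at
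least $z$, so $\alpha_z=N$ for $z\ge N$.  As a minimum of nondecreasing affine
functions of $z$, the sequence $\alpha_z$ is nondecreasing and concave.  Hence
$\delta$ is a partition of $N$.

Condition \eqref{eq:type} says precisely that $S(z)\le\alpha_z$ for every $z$,
so Theorem~\ref{thm:type} gives (i).  For (iii), we take $s=\delta$ and let
$M_k$ be the set of cells containing symbol $k$.
\end{proof}

\smallheading{Young diagrams}

The only member of $\mathcal A(r,r^*)$ is the matrix whose ones form the Young
diagram of $r$.  Parts (ii) and (iii) of Theorem~\ref{thm:rank} then show that
$\alpha_z$ is the largest number of cells of this diagram that can be filled
with $z$ symbols without a repetition in any line.  In the terminology of
\cite{CT}, $\delta$ is the \emph{chromatic difference sequence} of the diagram;
the formula for $\alpha_z$ in this case appears there.  Part (i) becomes the
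Latin tableau conjecture.

\begin{corollary}\label{cor:tableau}
A Latin tableau of shape $r$ with symbol counts $s$ exists if and only if the
chromatic difference sequence of the diagram of $r$ dominates $s$.
\end{corollary}

A partition is \emph{wide} if every partition formed by some of its parts
dominates its own conjugate \cite{CFGV}.

\begin{corollary}\label{cor:wide}
If $r$ is wide, then there is a Latin tableau of shape $r$ in which row $i$
contains exactly the symbols $1,\dots,r_i$, for every $i$.
\end{corollary}
\begin{proof}
We let $c=s=r^*$.  The partition $(r_{x+1},r_{x+2},\dots)$ dominates its
conjugate, so
\[
 C(y)=\sum_i\min\{r_i,y\}\le xy+\sum_{i>x}\min\{r_i,y\}\le xy+R(x+y)-R(x).
\]
Since $R(x+y)=\sum_k\min\{s_k,x+y\}$, this is \eqref{eq:proper} with
$\lambda=1$.  Hence there is a partial Latin square of type $(r,r^*,r^*)$.  Its
row--column and row--symbol incidence matrices both belong to
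$\mathcal A(r,r^*)$, so both are the Young diagram of $r$.
\end{proof}

\end{document}
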